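# Anosov actions of higher-rank lattices preserve a smooth volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a lattice in a semisimple Lie group $G$ with finite center, all of whose simple factors have real rank at least two. We prove that every $C^\infty$ action of $\Gamma$ on a closed manifold that contains one Anosov diffeomorphism preserves a smooth volume. This answers a question of Lee and Maldonado. Together with their theorem on volume-preserving actions, it shows that for simple $G$ every $C^\infty$ Anosov action of $\Gamma$ is smoothly conjugate to an affine action on an infranilmanifold. It also removes the lifting hypothesis from the smooth rigidity theorem of Brown, Rodriguez Hertz and Wang. A main step concerns arbitrary smooth actions: every measurable equivariant map from the Furstenberg boundary to the probability measures on the manifold is continuous.

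## 1. Introduction

Throughout, $G$ is a connected semisimple Lie group with finite center, all of whose simple factors have real rank at least $2$. We let $\Gamma<G$ be a lattice acting by $C^\infty$ diffeomorphisms on a closed connected manifold $M$. The action is *Anosov* if some $\gamma_0\in\Gamma$ acts as an Anosov diffeomorphism. Hurder conjectured that all such actions are essentially algebraic (see [GS]).

The best previous results are the following.

* Brown, Rodriguez Hertz and Wang [BRW1, Theorem 1.7, Corollary 1.8] treated the case where $M$ is a nilmanifold. If an Anosov action lifts to the universal cover, or preserves a probability measure, then on a finite-index subgroup it is $C^\infty$ conjugate to an action by automorphisms. For cocompact $\Gamma$ neither hypothesis is needed.
* Lee and Maldonado [LM, Theorem 1.1] recently treated arbitrary $M$, for $G$ simple. If an Anosov action preserves a smooth positive density, then it is $C^\infty$ conjugate to an affine action on an infranilmanifold. Earlier classifications [GS, DSVX] needed a volume and stronger hyperbolicity.
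* Brown and Lee [BL] removed the volume hypothesis in the smallest dimension for certain groups, such as lattices in $\mathrm{SL}(n,\mathbb R)$ acting on $n$-manifolds.

In general it was not known whether an Anosov action preserves any probability measure. Without one, cocycle superrigidity is unavailable. Lee and Maldonado ask whether there is always a smooth invariant density [LM, Question 1.2]. We prove that there is.

**Theorem A.** *Every $C^\infty$ Anosov action of $\Gamma$ on $M$ preserves a smooth positive density.*

Combining this with the two theorems quoted above gives unconditional classifications.

**Corollary B.** *Consider any $C^\infty$ Anosov action of $\Gamma$ on $M$.*

1. *If $G$ is simple, the action is $C^\infty$ conjugate to an affine action on an infranilmanifold.*
2. *If $M$ is a nilmanifold, then on a finite-index subgroup the action is $C^\infty$ conjugate to an action by automorphisms.*

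For non-simple $G$ and arbitrary $M$, Theorem A reduces the classification to the volume-preserving case, which we do not treat.

Theorem A follows from a result on arbitrary smooth actions, in any dimension. Let $P<G$ be a minimal parabolic subgroup.

**Theorem C.** *Consider any $C^\infty$ action of $\Gamma$ on $M$, and let $\nu\colon P\backslash G\to\operatorname{Prob}(M)$ be measurable and $\Gamma$-equivariant.*

1. *The map $\nu$ agrees almost everywhere with a continuous map.*
2. *Suppose that $\nu$ takes values in $\operatorname{Prob}(Y)$, where $Y\subset M$ is closed and $\Gamma$-invariant. Suppose that for some $\gamma_0\in\Gamma$, no nonzero vector of $TM|_Y$ has bounded orbit under $\{D\gamma_0^n\}_{n\in\mathbb Z}$. Then $\nu$ is constant almost everywhere.*

Theorems A and C do not depend on [LM] or [BRW1].

**Outline.** The map $\nu$ is a $P$-invariant measure on the suspension of the action. This measure describes typical orbits in $G/\Gamma$, whereas $\gamma_0$ gives information along a single exceptional orbit. The difficulty is to connect the two.

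In §§3–5 we extend the high entropy method of Einsiedler and Katok [EK] to this non-uniformly hyperbolic setting. We use normal forms [KS, Me] and the measurable connection of [EM]. In §6 we deduce that the law of the Oseledets splitting is continuous along typical horospheres, which gives Theorem C(1). In §7 we show that the typical Lyapunov exponents govern all orbit segments with endpoints in a compact set. This is in the spirit of [BFH], but the proof is different.

In §8 we show that if $\nu$ is not constant, then some tangent vector is expanded by neither $\gamma_0^n$ nor $\gamma_0^{-n}$. The model is a vector tangent to a circle in $P\backslash G$ on which $\gamma_0$ has north–south dynamics. Finally, property (T) produces the volume (§9).

## 2. Setting and quoted results

Write $G=KAN$ with $AN\subset P$, and let $P^-$ be the opposite parabolic subgroup. Linear functionals on $\mathfrak a$ are regarded as functions on $A$. For $b\in A$, let $N_b$ be the subgroup contracted by conjugation by $b$. Fix a right-invariant Riemannian metric $d$ on $G$ and put $|g|=d(e,g)$. By [LMR], $d|_\Gamma$ is bi-Lipschitz to a word metric.

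Let $X=(G\times M)/\Gamma$, where $[g,m]=[g\gamma^{-1},\gamma m]$. The group $G$ acts on the left. Let $\mathcal M$ be the compact convex set of probability measures on $X$ that project to Haar measure on $G/\Gamma$. A measure $\mu\in\mathcal M$ lifts to $\int\delta_g\otimes\nu_g\,dg$, where $\nu_{g\gamma^{-1}}=\gamma_*\nu_g$. So the maps in Theorem C are the $P$-invariant elements of $\mathcal M$, and the constant maps are the $G$-invariant elements. By the theorems of Mautner and Moore, the $A$-ergodic components of a $P$-invariant $\mu\in\mathcal M$ are $N$-invariant and lie in $\mathcal M$.

**From here through Proposition 6.1, $\mu\in\mathcal M$ is $AN$-invariant and $A$-ergodic.**

Identify the fibers of $X$ with $M$ using a Dirichlet domain. Fix $r$ and a compact subset of $G$. By [LMR], the logarithms of the $C^r$ norms of the corresponding fiber maps are bounded by an integrable function on $G/\Gamma$. Hence these norms grow subexponentially along typical orbits, and Pesin theory applies [BRW2, §§2–3], [BRW3].

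Let $E$ be the trivial line bundle, $TM$, or a bundle of jets of sections of $\mathbb R\oplus TM$. The induced bundle on $X$ splits into Oseledets spaces indexed by *weights* $\chi\in\mathfrak a^*$. Measurable $A$-equivariant linear maps preserve weights, and measurable $A$-invariant subbundles are graded. We write
$$TX=\mathfrak g\oplus F,\qquad F=\bigoplus_\chi F^\chi ,$$
where $F$ is induced by $TM$. A point is *typical* if it lies in a conull set on which all the almost-everywhere statements in use hold.

Call $a\in A$ *generic* if all its nonzero powers are ergodic, and no nonzero functional in the $\mathbb Z$-span of the weights of $TX$ vanishes on it. Almost every $a$ is generic. For such $a$ we use the following standard facts.

**Stable manifolds.** The stable manifold of a typical $x=[g,m]$ is $W(x)=N_ag\times W^F(x)$, where $W^F(x)\subset M$ is an injectively immersed $C^\infty$ submanifold.

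There are $\kappa,C_0>0$ with the following property. For every $r$ and $\eta>0$, there are Lyapunov charts of $W^F(a^nx)$, defined on the unit ball, and trivializations of $E$ over them. Their $C^{r+1}$ distortions and inverse sizes are $O(e^{\eta n})$. In these charts $a$ has the form $(v,e)\mapsto(f_n(v),\Phi_n(v)e)$, where
$$f_n(0)=0,\qquad \|Df_n\|\le e^{-\kappa},\qquad \|\Phi_n^{-1}\|\le C_0 .$$
By shrinking the charts, the remaining derivatives of $f_n$ and $\Phi_n^{-1}$ up to order $r+1$ can be made as small as we wish.

**Lyapunov manifolds.** Let $\Sigma$ be a convex cone spanned by finitely many functionals negative on $a$. There are $A$-equivariant leaves
$$W^\Sigma(x)=U^\Sigma g\times W^{\Sigma,F}(x)\subset W(x)$$
tangent to the nonzero weights in $\Sigma$. They do not depend on $a$, and they are contracted by every $b\in A$ that is negative on $\Sigma\setminus0$. For a ray $\rho$, the $W^\rho(x)$ are the coarse Lyapunov manifolds.

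**Entropy.** There is a measurable partition $\xi^\Sigma$ subordinate to $W^\Sigma$ such that $a\xi^\Sigma$ refines $\xi^\Sigma$. Its conditional measures determine leafwise Radon measures $\lambda^\Sigma_x$ on $W^\Sigma(x)$, up to scalars. Put $h(\Sigma)=H_\mu(a\xi^\Sigma\mid\xi^\Sigma)$.

We use two results of [BRW3, Part 3], which apply to $X$ as in [BRW2]. The first is the product formula: the entropy along $W$ is finite and
$$h(W)=\sum_{\rho(a)<0}h(\rho).\tag{2.1}$$
The second is the coarse Abramov–Rokhlin formula. If $\rho$ contains a root, then $h(\rho)$ is the Haar entropy along $U^\rho$ plus the entropy along $W^{\rho,F}$. In particular, for such $\rho$,
$$\lambda^\rho_x\text{ is not carried by the fiber through }x.\tag{2.2}$$

## 3. Unipotent coordinates on stable manifolds

Fix a generic $a$. For $\Delta\in\mathbb R$, let $\mathcal P_\Delta(E)$ be the space of smooth sections $s$ of $E$ along $W^F(x)$ such that, for all $k$ and all $\varepsilon>0$,
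$$\limsup_{n\to\infty}\tfrac1n\log\|a^ns\|_{C^k(B_n)}\le\Delta .$$
Here $B_n\subset W^F(a^nx)$ is the ball of radius $e^{-\varepsilon n}$ about $a^nx$. Points of $W(x)$ converge exponentially under $a$, and $\varepsilon$ is arbitrary. So this space depends only on the leaf $W(x)$. It is also $A$-equivariant.

**Lemma 3.1.** *Let $x$ be typical.*

(a) *For large $r$, the $r$-jet at $x$ maps $\mathcal P_\Delta(E)$ isomorphically onto the sum of the weight spaces with $\chi(a)\le\Delta$ in the space of $r$-jets along $W^F(x)$. Thus each typical point of the leaf defines a grading of $\mathcal P_\Delta(E)$.*

(b) *The ring $\mathcal O=\bigcup_\Delta\mathcal P_\Delta(\mathbb R)$ is a polynomial ring in elements $z_1,\dots,z_l$ that are homogeneous at $x$. Their weights are $-\chi_i$, where the $\chi_i$ are the weights of $TW^F$. The map $z\colon W^F(x)\to\mathbb R^l$ is a diffeomorphism taking $x$ to $0$, and*
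$$W^{\Sigma,F}(x)=\{z_i=0\text{ for all }\chi_i\notin\Sigma\}.$$

(c) *For large $\Delta$, evaluation $\mathcal P_\Delta(E)\to E$ is onto at every point of the leaf. For large $r$, the $r$-jet map is injective at every point of the leaf.*

*Proof.* (a) In Lyapunov charts, consider the pullback $L_ns=\Phi_n^{-1}\cdot(s\circ f_n)$. On sections with zero $r$-jet at $0$, normed by $\sup\|D^{r+1}s\|$, it has norm at most $2C_0e^{-\kappa(r+1)}$. For large $r$ this is less than $e^{-\Delta-1}$. The estimate on a ball of radius $t$ uses $s$ only on the ball of radius $e^{-\kappa}t$.

Hence a section with zero $r$-jet and $C^{r+1}$ growth rate less than $\Delta+1$ vanishes on all the charts. Their preimages exhaust the leaf, so the jet map is injective. Its image clearly lies in the stated sum.

Conversely, take a jet in that sum, and let $s_n$ be the polynomial representing its image under $a^n$ in the $n$-th chart. Then $L_ns_{n+1}-s_n$ has zero $r$-jet and norm $O(e^{(\Delta+O(\eta))n})$. So $L_j\cdots L_{n-1}s_n$ converges in $C^{r+1}$ for each $j$. The limits define a section on the whole leaf with the given jet and with growth rate at most $\Delta+O(\eta)$.

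For large $r$, the stated sum in the $(r+1)$-jets projects isomorphically onto the one in the $r$-jets. By the uniqueness just proved, the section is independent of $r$ and $\eta$. It therefore lies in $\mathcal P_\Delta(E)$.

(b) The algebra of jets of functions is graded. It is generated by homogeneous lifts of a homogeneous basis of the cotangent space. Since $\mathcal P_\Delta\mathcal P_{\Delta'}\subset\mathcal P_{\Delta+\Delta'}$, part (a) shows that the monomials in the corresponding $z_i$ form a basis of $\mathcal O$.

Choose the $z_i=z_i^x$ measurably, with jets of norm one. Then $z^{a^nx}\circ a^n=Q_n\circ z^x$, where the $Q_n$ are polynomial automorphisms of $\mathbb R^l$ tending to $0$ locally uniformly. By recurrence, for infinitely many $n$ the map $z^{a^nx}$ is a diffeomorphism between neighborhoods of definite size. Their preimages under $a^n$ and $Q_n$ exhaust $W^F(x)$ and $\mathbb R^l$. So $z^x$ is a diffeomorphism.

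If $\chi_i\notin\Sigma$, choose $b$ negative on $\Sigma\setminus 0$ with $\chi_i(b)>0$. For $y\in W^{\Sigma,F}(x)$ we have $z_i(y)=(b^nz_i)(b^ny)$, and this tends to $0$ along recurrence times. So $W^{\Sigma,F}(x)$ lies in the stated coordinate subspace. By dimension it contains a neighborhood of $x$ in that subspace. The subspace is equivariant, being the zero set of all homogeneous elements with weight outside $-\Sigma$. Recurrence under $a$ gives equality.

(c) Both properties hold near typical points. Every point of the leaf is carried into such a neighborhood by some $a^n$. ∎

Fix $E$ and a large $\Delta$, and put $V=\mathcal P_\Delta(\mathbb R)\oplus\mathcal P_\Delta(E)$. The filtration of $V$ by growth rate depends only on the leaf. Since $a$ is generic, the associated graded space $\operatorname{gr}V$ is graded by weights. The grading of $V$ at a typical point $y$ gives an isomorphism $\varphi_y\colon V\to\operatorname{gr}V$.

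Let $\mathcal U^F$ be the group of linear automorphisms of $\operatorname{gr}V$ that preserve the two summands, equal the identity modulo terms of smaller growth rate, and on the first summand extend to ring automorphisms of $\operatorname{gr}\mathcal O$. Put
$$\mathcal U=N_a\times\mathcal U^F,\qquad \mathcal T=N_ag\times\mathcal U^F\varphi_x ,$$
and let $p\colon\mathcal U\to N_a$ be the projection. The unipotent group $\mathcal U$ acts simply transitively on $\mathcal T$. Both depend only on the leaf, $A$-equivariantly.

The Lie algebra $\mathfrak u$ of $\mathcal U$ is graded by weights negative on $a$. Jets at a point $y$ give norms on $V$, on the summands of $\operatorname{gr}V$, and on $\mathfrak u$. These norms vary continuously along the leaf near typical points. For them, the grading of $\mathfrak u$ is its Oseledets splitting.

A typical $y=[ng,m']\in W(x)$ has a lift $\hat y=(ng,\varphi_y)\in\mathcal T$. Define $\tau(x,y)\in\mathcal U$ by $\hat y=\tau(x,y)\hat x$.

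There is also a polynomial projection $\mathcal T\to W(x)$ sending $\hat y$ to $y$. Indeed, the weight-zero component of any $\varphi\in\mathcal U^F\varphi_x$ is a character of $\mathcal O$. By Lemma 3.1(b), it is evaluation at a point.

Let $\Psi$ be the finite set of rays containing weights of $\mathfrak u$. Call $\Sigma\subset\Psi$ *convex* if it contains every ray of $\Psi$ in the cone it spans. We also write $\Sigma$ for this cone, and $\mathcal U^\Sigma$ for the corresponding subgroup.

**Lemma 3.2.** *For typical $x$ and typical $y\in W(x)$, we have $y\in W^\Sigma(x)$ if and only if $\tau(x,y)\in\mathcal U^\Sigma$.*

*Proof.* The $N_a$-coordinate is clear. Suppose $y\in W^\Sigma(x)$, and let $b$ be negative on $\Sigma$. Along recurrence times, the norms on $V$ at $b^nx$ and $b^ny$ are comparable. So each $s\in V$ has the same forward $b$-exponent at $x$ and at $y$. Thus every weight occurring in $\varphi_y\varphi_x^{-1}$ is nonpositive on all such $b$, and hence lies in the cone $\Sigma$.

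Conversely, $z_i(y)$ is the weight-zero component of $\tau(x,y)\varphi_x(z_i)$. If $\tau(x,y)\in\mathcal U^\Sigma$, this vanishes whenever $\chi_i\notin\Sigma$. Now apply Lemma 3.1(b). ∎

Let $\mu_x^\Sigma$ be the image of $\lambda_x^\Sigma$ under $y\mapsto\tau(x,y)$. It is a Radon measure on $\mathcal U^\Sigma$, and for typical $x$ its support contains $e$. For typical $y\in W^\Sigma(x)$,
$$\mu_y^\Sigma\propto\mu_x^\Sigma\,\tau(x,y)^{-1}.\tag{3.1}$$
By Lemma 3.2, if $\Sigma'\subset\Sigma$, then the conditional measures of $\mu_x^\Sigma$ along $\mathcal U^{\Sigma'}$-orbits are given by the $\mu_y^{\Sigma'}$.

## 4. Product structure

Let $\Sigma\subset\Psi$ be convex, let $\rho$ be an extreme ray of $\Sigma$, and put $\Sigma'=\Sigma\setminus\{\rho\}$. Then $\mathcal U^{\Sigma'}$ is normal in $\mathcal U^\Sigma$. Every point of $\mathcal U^\Sigma\hat x$ is uniquely $tu\hat x$ with $t\in\mathcal U^\rho$ and $u\in\mathcal U^{\Sigma'}$. The coordinate $t$ labels the $\mathcal U^{\Sigma'}$-orbits, and $u$ labels the $\mathcal U^\rho$-orbits.

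A *rectangle* is a product set in these coordinates. This notion is independent of the base point and is preserved by $A$. In this section we identify typical points with their lifts.

**Lemma 4.1.** *There are $k\ge1$ and a measurable family of disjoint bounded open rectangles, whose union $B$ has positive $\mu$-measure, with the following property. If $R,R'$ are in the family and $n\ge k$, then $a^nR$ is either disjoint from $R'$, or contained in $R'$ with diameter exponentially small in $n$.*

*Proof.* We adapt an argument of [LS]. Choose measurably a typical point $c$ in each atom of $\xi^\Sigma$. Using the norm at $c$, put
$$\varrho_c(tu\hat c)=\max(|\log t|,|\log u|),\qquad R_r(c)=\{\varrho_c<r\}.$$
Restrict to a family of atoms of positive measure for which the following hold, with uniform constants.

* The leafwise ball $B(c,2\delta)$ lies in the atom of $c$. On it, the norms on $\mathfrak u$ vary by a factor of at most $2$.
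* $R_{3r_0}(c)$ projects into $B(c,\delta)$.
* For $n\geq 0$, the diameter of $a^nB(c,\delta)$ and the norm of $a^n$ on $\mathfrak u$ at $c$ are at most $Ce^{-\kappa' n}$.

Let $r\in[r_0,2r_0]$ and let $n$ be large. If $a^nR_r(c)$ meets $R_r(c')$, then $a^nc\in B(c',2\delta)$. So $a^nR_r(c)$ has diameter at most $C'e^{-\kappa' n}$ in the coordinates at $c'$. If moreover it is not contained in $R_r(c')$, then $|\varrho_{c'}-r|\le C'e^{-\kappa' n}$ on it.

Let $\varepsilon_n(r)$ be the measure of the set of points satisfying this last inequality for some $c'$. Then $\int\varepsilon_n(r)\,dr\le2C'e^{-\kappa' n}$. Fix $r$ with $\sum_n\varepsilon_n(r)<\infty$. Then fix a large $k$ with
$$\sum_{n\ge k}\varepsilon_n(r)<\mu\Big(\bigcup_cR_r(c)\Big).$$
Discard every $R_r(c)$ that violates the conclusion for some $n\ge k$. Since $\mu$ is invariant, the remaining rectangles have positive measure. ∎

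**Proposition 4.2.** *For typical $x$, we have $\mu_x^\Sigma\propto\mu_x^\rho*\mu_x^{\Sigma'}$.*

*Proof.* Put $T=a^{-k}$. For $x\in B$, let $R(x)$ be its rectangle. Define $\mathcal Q_j(x)=T^{-n}R(T^nx)$, where $n$ is the $j$-th return time of $x$ to $B$. By Lemma 4.1, $\mathcal Q_j(x)\subset R(x)$, and all typical points of $\mathcal Q_j(x)$ have the same first $j$ return times. So distinct members of $\mathcal Q_j$ are disjoint as subsets of $\mathcal T$. They partition each $R$ modulo a null set, and their diameters tend to $0$ as $j\to\infty$.

Let $\Sigma_*$ be one of $\Sigma,\rho,\Sigma'$, and write $\lambda_x=\lambda_x^{\Sigma_*}$ and $\xi=\xi^{\Sigma_*}$. Put $\psi(x)=\log[\lambda_x(R(x))/\lambda_x(\xi(x))]$. With $n$ as above,
$$-\log\frac{\lambda_x(\mathcal Q_j(x))}{\lambda_x(R(x))}=-\log\frac{\lambda_x((T^{-n}\xi)(x))}{\lambda_x(\xi(x))}+\psi(x)-\psi(T^nx).$$
By Kac's formula, the first term on the right has integral $jk\,h(\Sigma_*)$ over $B$. The left side is nonnegative. A coboundary that is bounded below by an integrable function has integral zero. So the left side also has integral $jk\,h(\Sigma_*)$.

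Let $\omega$ be the normalized measure on a rectangle $R$, with marginals $\omega_1,\omega_2$ in the coordinates $t,u$. We have shown that
$$\int_B\big[H_\omega(\mathcal Q_j)-H_\omega(\mathcal Q_j\mid t)-H_\omega(\mathcal Q_j\mid u)\big]\,d\mu=jk\big[h(\Sigma)-h(\Sigma')-h(\rho)\big].\tag{4.1}$$

The next inequality is a form of one in [KRV]. For $Q=Q_1\times Q_2\in\mathcal Q_j$, the function $\omega(Q\mid t)$ vanishes outside $Q_1$. By Jensen's inequality, $Q$ contributes at most $\omega(Q)\log[\omega_1(Q_1)/\omega(Q)]$ to $H_\omega(\mathcal Q_j\mid t)$. The analogous bound holds for $u$. Therefore the integrand in (4.1) is at least
$$\sum_Q\omega(Q)\log\frac{\omega(Q)}{(\omega_1\times\omega_2)(Q)}\ \ge\ 0 .\tag{4.2}$$
The last inequality holds because disjointness gives $\sum_Q(\omega_1\times\omega_2)(Q)\le1$.

Thus $h(\Sigma)\ge h(\rho)+h(\Sigma')$ for every pair $(\Sigma,\rho)$. Any such pair occurs in a chain from $\Psi$ to $\varnothing$ that removes one extreme ray at a time. By (2.1), equality holds at every step of the chain.

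Hence (4.2) vanishes, and $\omega(Q)=(\omega_1\times\omega_2)(Q)$ for all $Q$ and $j$. So $\omega=\omega_1\times\omega_2$. By recurrence, the rectangles $T^nR(T^{-n}x)$ exhaust $\mathcal U^\Sigma\hat x$ along a subsequence. Therefore $\mu_x^\Sigma$ is a product measure. Its factors are its conditional measures. ∎

We record three consequences, for typical $x$ and $y$. Removing extreme rays successively gives
$$\mu_x^\Sigma\propto\mu_x^{\rho_1}*\dots*\mu_x^{\rho_s}.\tag{4.3}$$
Any two distinct rays $\rho,\sigma$ are extreme in the cone they span. So
$$\mu_y^\rho\propto\mu_x^\rho\qquad\text{if }y\in W^\sigma(x)\text{ and }\sigma\ne\rho.\tag{4.4}$$
Finally, the identity $tu\hat x=(tut^{-1})t\hat x$ gives
$$\mu_y^{\Sigma'}\propto t\,\mu_x^{\Sigma'}\,t^{-1}\qquad\text{if }y\in W^\rho(x)\text{ and }t=\tau(x,y).\tag{4.5}$$

## 5. Invariance from commutators

Define the closed subgroup
$$I_x^\Sigma=\{v\in\mathcal U^\Sigma:\mu_x^\Sigma v\propto\mu_x^\Sigma\}.$$
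It is contained in $\operatorname{supp}\mu_x^\Sigma$. It is $A$-equivariant, so its Lie algebra is graded. It is also connected. Otherwise the distance from $e$ to its other components would be a positive finite function tending to $0$ along $a$-orbits, contradicting recurrence.

For a ray $\sigma\in\Sigma$ we have
$$I_x^\Sigma\cap\mathcal U^\sigma\subset I_x^\sigma.\tag{5.1}$$
Indeed, by (3.1) and (4.4), the measure $\mu_x^\Sigma v^{-1}$ is proportional to the product (4.3) with $\mu_x^\sigma$ replaced by $\mu_x^\sigma v^{-1}$. This holds for $\mu^\sigma_x$-almost every $v$, and so for every $v\in\operatorname{supp}\mu_x^\sigma$. By (4.3), this support contains $I_x^\Sigma\cap\mathcal U^\sigma$. Uniqueness of the factors gives (5.1).

**Lemma 5.1.** *With $\Sigma,\rho,\Sigma'$ as in §4, let $t\in\operatorname{supp}\mu_x^\rho$ and $u\in\operatorname{supp}\mu_x^{\Sigma'}$. Then $tu^{-1}t^{-1}u\in I_x^{\Sigma'}$.*

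*Proof.* By (4.3) and (4.4), $\mu^{\Sigma'}$ is constant along $W^\rho$. By (4.5), conjugation by $t$ therefore preserves $\mu_x^{\Sigma'}$ up to a scalar.

Apply this at a typical point $u\hat x$. There $\mu^\rho$ is unchanged, and $\mu^{\Sigma'}$ becomes $\mu_x^{\Sigma'}u^{-1}$. We obtain
$$\mu_x^{\Sigma'}u^{-1}\propto t\mu_x^{\Sigma'}u^{-1}t^{-1}\propto\mu_x^{\Sigma'}tu^{-1}t^{-1}.$$
This extends to the whole supports by continuity. ∎

**Proposition 5.2.** *For each ray $\rho$ containing a root, there is a generic $a$, negative on $\rho$, such that $p(I_x^\rho)=U^\rho$ for every choice of $E$ and large $\Delta$.*

*Proof.* We use the following consequence of $\mathfrak{sl}_2$-theory. If $\beta,\beta',\beta+\beta'$ are roots and $\langle\beta+\beta',\beta\rangle>0$, then
$$[Z,\mathfrak g^{\beta'}]=\mathfrak g^{\beta+\beta'}\qquad\text{for every nonzero }Z\in\mathfrak g^\beta.\tag{5.2}$$
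At least one of $\beta,\beta'$ has positive product with their sum. So $[\mathfrak g^\beta,\mathfrak g^{\beta'}]=\mathfrak g^{\beta+\beta'}$ whenever $\beta+\beta'$ is a root.

Work in one simple factor. Its indivisible roots form a reduced irreducible root system $\Phi_0$ of rank at least $2$. For $\beta\in\Phi_0$, with ray $[\beta]$, let $\mathfrak s^\beta$ be the span of the $\mathfrak g^\beta$-components of $\log p(t)$ for $t\in\operatorname{supp}\mu_x^{[\beta]}$. This depends only on $\lambda_x^{[\beta]}$, and not on $a$, $E$ or $\Delta$.

Suppose that $\beta,\beta',\beta+\beta'\in\Phi_0$, and take $a$ negative on $\beta$ and $\beta'$. Apply Lemma 5.1 to the cone they span. Take the component of weight $\beta+\beta'$ in the logarithm of the commutator. Since the Lie algebra of $I_x^{\Sigma'}$ is graded, (5.1) gives
$$[\mathfrak s^\beta,\mathfrak s^{\beta'}]\subset\mathfrak g^{\beta+\beta'}\cap\operatorname{Lie}p\big(I_x^{[\beta+\beta']}\big)\subset\mathfrak s^{\beta+\beta'}.\tag{5.3}$$

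Call $\beta$ *full* if $\mathfrak s^\beta=\mathfrak g^\beta$. By (5.3), the full roots are closed under addition in $\Phi_0$. Positive roots are full because $\mu$ is $N$-invariant.

Let $\vartheta$ be the highest root of $\Phi_0$. Since the rank is at least $2$, the functional $2\vartheta$ is not a root. So $\mathfrak s^{-\vartheta}\ne0$ by (2.2). Write $\vartheta=\delta+\delta'$ with $\delta,\delta'\in\Phi_0$ positive; both have positive product with $\vartheta$. By (5.2) and (5.3), the roots $-\delta=-\vartheta+\delta'$ and $-\delta'=-\vartheta+\delta$ are full. Hence $-\vartheta$ is full. Every root is obtained from $-\vartheta$ by successively adding simple roots, so every root in $\Phi_0$ is full.

Finally, write the indivisible root in $\rho$ as $\beta+\beta'$ with $\beta,\beta'\in\Phi_0$, and take $a$ negative on both. By (5.3), $p(I_x^\rho)$ contains $\exp\mathfrak g^{\beta+\beta'}$. By (5.2), this generates $U^\rho$. ∎

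The next corollary needs the absence of only the exact weight $\beta$. The nonresonance criterion of [BRW2] needs the absence of all its positive multiples.

**Corollary 5.3.** *If $\beta$ is a root and $F^\beta=0$, then $\mu$ is invariant under $\exp\mathfrak g^\beta$.*

*Proof.* Let $\rho=[\beta]$ and take $a$ as in Proposition 5.2. Let $q_x(v)\in W(x)$ be the projection of $v\hat x$. Right translation on $\mathcal U$ descends through $q_x$ to a polynomial action on $W(x)$. The orbits of the unipotent group $I_x^\rho$ are closed submanifolds. By the definition of $I_x^\rho$, the measure $\lambda_x^\rho$ is an integral of measures in the smooth classes of these orbits.

At a typical point $y$, the orbit is $q_y(I_y^\rho)$. Every $Z\in\mathfrak g^\beta$ has a lift of weight $\beta$ in $\operatorname{Lie}I_y^\rho$. The differential of $q_y$ at $e$ is equivariant, so it sends this lift into $\mathfrak g^\beta\oplus F^\beta=\mathfrak g^\beta$. Its image is therefore $Z$.

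So the vector field $Z$ is tangent to almost every orbit at almost every point, and hence at every point. Its flow preserves these orbits and their smooth measure classes. Thus $\exp\mathfrak g^\beta$ preserves the measure class of $\mu$.

A nonsingular action of a Lie group is continuous on $L^1$. For $v\in\exp\mathfrak g^\beta$, it follows that
$$\|v_*\mu-\mu\|=\|(a^nva^{-n})_*\mu-\mu\|\to0$$
in total variation. ∎

## 6. Continuity

Let $\mathcal Z$ be the space of pairs consisting of a point $m\in M$ and a splitting of $T_mM$ into subspaces of dimensions $\dim F^\chi$. Let $\Lambda(g)\in\operatorname{Prob}(\mathcal Z)$ be the law of $(m,(F^\chi(g,m))_\chi)$ when $m$ has law $\nu_g$. Then $\Lambda$ is left $A$-invariant and $\Gamma$-equivariant.

**Proposition 6.1.** *Let $a$ be generic. For almost every $g$, the map $n\mapsto\Lambda(ng)$ agrees almost everywhere on $N_a$ with a continuous map $N_a\to\operatorname{Prob}(\mathcal Z)$.*

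*Proof.* Consider a space with a continuous map to a simply connected nilpotent group $U$. A *plaque* is a measure $s_*(\phi\,du)$, where $0\le\phi\in C_c(U)$ and $s$ is a continuous section over $\operatorname{supp}\phi$. A measure is *laminated* over $U$ if it is an integral of plaques against a $\sigma$-finite measure. This property is preserved by restriction to open sets. It is also preserved by continuous maps over $U$ defined on the support.

We will use the following observation, valid for any $E$.

$(*)$ If the lifts of typical points $y_j$ converge in $\mathcal T$, then the $y_j$ converge in the leaf, and the Oseledets splittings of $E$ at $y_j$ converge to a splitting.

Indeed, the projections defining the gradings of $\mathcal P_\Delta(E)$ converge. Evaluation intertwines them with the projections on $E$, and it is onto at the limit point by Lemma 3.1(c).

*Step 1. For $E=TM$ and every $\rho\in\Psi$, the measure $\mu_x^\rho$ is laminated over $U^\rho$.*

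This is trivial if $U^\rho=\{e\}$. Otherwise choose $a'$ for $\rho$ by Proposition 5.2. Let $E'$ be the bundle of $r$-jets of sections of $\mathbb R\oplus TM$, with $r$ so large that $V$ injects into $r$-jets. Let $\mathcal T'$, $\mu'$ and $I'$ be the objects $\mathcal T$, $\mu_x^\rho$ and $I_x^\rho$ built from $a'$ and $E'$.

The measure $\mu'$ is an integral of left translates of a measure on $I'$ with continuous density. Since $I'\to U^\rho$ is onto, it is a trivial fiber bundle. So $\mu'$ is laminated.

Suppose the lifts of typical points $y_j\in W^\rho(x)$ converge in $\mathcal T'$. By $(*)$ and Lemma 3.1(b), the $y_j$ converge in $W^\rho(x)$ and the splittings of $E'$ converge. At every point, $V$ embeds in the quotient of $E'$ obtained by restricting jets to $W^F(x)$. At typical points these maps respect gradings. Hence the gradings of $V$ at $y_j$ converge, which means that the lifts converge in $\mathcal T$.

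Thus $\mu_x^\rho$ is the image of $\mu'$ under a continuous map over $U^\rho$ defined on $\operatorname{supp}\mu'$. So it is laminated.

*Step 2. Continuous minorants.*

Multiplication $\prod_iU^{\rho_i}\to N_a$ is a diffeomorphism preserving Haar measure. So a product of plaques is a plaque, and by (4.3), $\mu_x^\Psi$ is laminated over $N_a$. By $(*)$, its image in $N_a\times\mathcal Z$ is laminated.

The lift of $\mu$ to $G\times M$ disintegrates over $N_a\backslash G$ into the measures $\int\delta_{ng}\otimes\nu_{ng}\,dn$. Each of these is an integral of leafwise measures restricted to the interiors of atoms of $\xi^\Psi$. Hence $\int\delta_n\otimes\Lambda(ng)\,dn$ is laminated for almost every $g$. That is,
$$\Lambda(ng)=\int\phi_\iota(n)\,\delta_{s_\iota(n)}\,d\iota\qquad\text{for almost every }n .$$
Restrict this integral to increasing sets of finite measure on which the $\phi_\iota$ are uniformly bounded. By dominated convergence, we obtain weakly continuous families of finite measures that increase to $\Lambda(ng)$ for almost every $n$.

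*Step 3. No loss of mass.*

Call $g$ *$\varepsilon$-good* on an open set $O\subset N_a$ if there is a weakly continuous family $\Lambda'(n)$, $n\in O$, of mass greater than $1-\varepsilon$, with $\Lambda'(n)\le\Lambda(ng)$ almost everywhere. By Step 2 and Fubini's theorem, almost every $g$ is $\varepsilon$-good on some ball about $e$. This property depends only on $g\Gamma$.

If $a^jg$ is $\varepsilon$-good on $O$, then $g$ is $\varepsilon$-good on $a^{-j}Oa^j$. By recurrence, almost every $g$ is $\varepsilon$-good on every bounded open set, for every $\varepsilon$. So on bounded sets, $n\mapsto\Lambda(ng)$ is an essentially uniform limit, in total variation, of weakly continuous families. The proposition follows. ∎

**From now through §8, $\mu\in\mathcal M$ is $P$-invariant and $P$-ergodic.** The weights of $F$ and their multiplicities are $P$-invariant functions, hence constant. Corollary 5.3 and Proposition 6.1 hold for $\mu$, by integration over its $A$-ergodic components.

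Order the weights $\chi_1,\chi_2,\dots$ of $F$ decreasingly on a generic element $a_+$ of the positive chamber. Put $F_i=\bigoplus_{j\le i}F^{\chi_j}$. This flag is defined by growth rates under $a_+^{-n}$, so it is $P$-invariant. Let $\Lambda^\flat(g)$ be its law under $\nu_g$, a probability measure on the flag bundle of $M$. Then $\Lambda^\flat$ is a measurable equivariant map on $P\backslash G$.

Apply Proposition 6.1 with $a=a_+^{-1}$. The cells $PN_ag$ are open, and they cover $P\backslash G$ as $g$ ranges over any conull set. Therefore
$$\Lambda^\flat\text{ has a continuous, }\Gamma\text{-equivariant version on }P\backslash G.\tag{6.1}$$
Projecting to $M$, and integrating over $P$-ergodic components in the general case, proves **Theorem C(1)**.

## 7. The exponents govern all orbit segments

Define $H_g(\gamma)\in\mathfrak a$ by $g\gamma^{-1}\in N\exp(-H_g(\gamma))K$. The difference $H_g(\gamma)-H_g(\gamma')$ depends only on $\zeta=Pg$. If $b\in A$ and $bg\gamma^{-1}$ lies in a fixed compact set, then $H_g(\gamma)=\log b+O(1)$.

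Using quotient norms, set
$$d_\zeta(\gamma,\gamma')=\int\max_i\sup_{0\ne v\in F_i/F_{i-1}}\Big|\log\frac{\|D\gamma\,v\|}{\|D\gamma'v\|}-\chi_i\big(H_g(\gamma)-H_g(\gamma')\big)\Big|\,d\Lambda^\flat(\zeta).$$
This measures the average deviation from the growth predicted by the weights. It is a $\Gamma$-equivariant family of pseudometrics on $\Gamma$, continuous in $\zeta$ by (6.1). By [LMR], there is $C$ such that the integrand is at most $C\,d(\gamma,\gamma')$.

**Proposition 7.1.** *Let $\Omega\subset G$ be compact. Then $d_{Pg}(e,\gamma)=o(t)$ as $t\to\infty$, uniformly over $g\in\Omega$, $b\in A$ and $\gamma\in\Gamma$ with $|b|\le t$ and $bg\gamma^{-1}\in\Omega$.*

*Proof.* Extend $d_\zeta$ to $G$ by
$$\tilde d_\zeta(g,g')=\min\Big\{Cd(g,g'),\ \inf_{\gamma,\gamma'}\big[Cd(g,\gamma)+d_\zeta(\gamma,\gamma')+Cd(\gamma',g')\big]\Big\}.$$
Since $d_\zeta\le Cd$ on $\Gamma$, this is a pseudometric that agrees with $d_\zeta$ on $\Gamma$.

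For $s\in P$ and $z=g\Gamma$, define the *cost* $\ell(s,z)=\tilde d_{Pg}(g,sg)$. It is continuous, symmetric and subadditive along $P$-orbits. Moreover $\ell(s,z)\le C|s|$ for all $z$, including points in the cusps. We must show that $\ell(b,z)=o(t)$ when $z$ and $bz$ lie in a fixed compact set.

*Equidistributed segments are cheap.* Let $H\in\mathfrak a$ be a unit vector. For almost every $z$, Oseledets' theorem and bounded convergence give $\ell(\exp RH,z)=o(R)$ along the returns to a compact set. By the subadditive ergodic theorem,
$$\frac1R\int_{G/\Gamma}\ell(\exp RH,z)\,dz\to0 .$$
The convergence is uniform in $H$, because these functions of $H$ are uniformly Lipschitz. By subadditivity,
$$\ell(\exp SH,y)\le\frac1R\int_0^S\ell\big(\exp RH,\exp(sH)y\big)\,ds+2CR .$$
Suppose $S=O(t)$ and $y$ is a random point. Suppose that as $t\to\infty$, the law of $\exp(sH)y$ tends to Haar measure, uniformly for $\sqrt t\le s\le S$. The integrand is bounded and continuous, so the expected cost of this segment is $o(t)$.

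It therefore suffices to join $z$ to $bz$ by a bounded number of such segments and of steps of bounded length.

*The path.* Let $L$ be a large constant, chosen below. The constants in exponents below do not depend on $L$. Let $c\in A$ be the element on which every simple root equals $Lt$. Let $n$ be uniform in the unit ball of $N$. Let $w\in N$ be independent of $n$, with a smooth density whose derivatives are $e^{O(t)}$, supported in a ball of radius $e^{-C_1t}$. Choose $C_1$ so that $bwb^{-1}$ is bounded.

We travel
$$z\ \to\ nwz\ \to\ cnwz\ \dashrightarrow\ c(b^{-1}nb)wz=cb^{-1}\cdot nbwz\ \to\ nbwz\ \to\ bz .$$
The first and last steps are bounded. For large $L$, the elements $c$ and $cb^{-1}$ lie well inside the positive chamber. So the two $A$-segments consist of expanding translates of unit pieces of $N$-orbits, based in a compact set. They equidistribute by mixing [KM].

It remains to realize the dashed arrow for each fixed $n$, using the randomness of $w$. The spaces $\mathfrak g^\alpha$, for $\alpha$ simple, generate $\operatorname{Lie}N$. So products of a bounded number of bounded elements of the sets $\exp\mathfrak g^\alpha$ cover a neighborhood of $e$ in $N$. Conjugating by $A$, we can write $(b^{-1}nb)n^{-1}$ as a product of a bounded number of elements $u=\exp Z$, with $Z\in\mathfrak g^\alpha$ for some simple $\alpha$ and $\|Z\|\le e^{C_2t}$.

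So it suffices to join $cn'wz$ to $cun'wz$ for one such $u$, where $n'\in N$ and $|n'|=O(t)$. Let $c'\in A$ satisfy $\alpha(c')=-C_2t$, with all other simple roots equal to $Lt$. Then $c'uc'^{-1}$ is bounded, and we travel
$$cn'wz\ \to\ c'n'wz\ \to\ c'un'wz\ \to\ cun'wz .$$
The points of these two $A$-segments have the form $c''n''wz$, where $n''\in N$ and $|n''|=O(t)$. On $c''$, one simple root is at least $-C_2t$ and all the others equal $Lt$. We show that these points equidistribute.

Conjugation by $c''$ expands $P^-$ by at most $e^{O(t)}$. Let $q\in P^-$ be random, with a smooth density on a ball of radius $e^{-C_3t}$. For large $C_3$, both $c''qc''^{-1}$ and $n''^{-1}qn''$ tend to $e$. So we may replace our point by
$$c''qn''wz=c''n''\cdot(n''^{-1}qn'')wz .$$
The point $(n''^{-1}qn'')wz$ has a smooth density $\psi$ on a fixed compact subset of $G/\Gamma$, with Sobolev norms $e^{O(t)}$.

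Exponential decay of matrix coefficients (see [KSp]) gives $\kappa_0>0$ such that, for $\phi\in C_c^\infty(G/\Gamma)$,
$$\Big|\int\phi(c''n''y)\psi(y)\,dy-\int\phi\Big|\le C_\phi\, e^{O(t)}e^{-\kappa_0\delta}.$$
Here $\delta$ is the smallest length of the projections of $c''n''$ to the simple factors of $G$. Every factor has at least two simple roots. So $\delta\ge\kappa_1Lt-O(t)$ for some $\kappa_1>0$. For large $L$ the error tends to $0$, uniformly in all choices. ∎

## 8. Proof of Theorem C(2)

By ergodic decomposition, we may assume that $\mu$ is $P$-ergodic. We must show that it is $G$-invariant.

By compactness there is $n_0$ such that $\max_{|j|\le n_0}\|D\gamma_0^jv\|\ge2\|v\|$ for all $v\in TM|_Y$. So $\max_{|j|\le n}\|D\gamma_0^jv\|$ grows exponentially in $n$, and is attained within $n_0$ of $j=\pm n$. Thus there is $\kappa>0$ such that $\max_\pm\|D\gamma_0^{\pm n}v\|\ge e^{2\kappa n}\|v\|$ for all such $v$ and all large $n$.

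Choose $g_0$ such that $g_0\gamma_0g_0^{-1}=a_0k_0u_0$ is a Jordan decomposition with $a_0$ in the closed positive chamber, $k_0$ elliptic and $u_0$ unipotent. Then
$$a_0^{\pm n}g_0\gamma_0^{\mp n}=(k_0u_0)^{\mp n}g_0 .$$
A unipotent orbit in $G/\Gamma$ spends more than $3/4$ of its time, in each direction, in some compact set [Da]. Also $|u_0^n|=O(\log n)$. So along a sequence $n\to\infty$, which we fix, there are $\eta_{\pm n}\in\Gamma$ of word length $O(\log n)$ with the following property. For $\gamma_{\pm n}=\eta_{\pm n}\gamma_0^{\pm n}$, the elements $a_0^{\pm n}g_0\gamma_{\pm n}^{-1}$ stay in a compact set. For large $n$ we have
$$\max_\pm\|D\gamma_{\pm n}v\|\ge e^{\kappa n}\|v\|\qquad(v\in TM|_Y).\tag{8.1}$$

Let $\mathfrak g=\mathfrak g_-\oplus\mathfrak g_0\oplus\mathfrak g_+$ be the contracted, neutral and expanded subspaces of $\operatorname{Ad}a_0$. Choose $Z_-,Z_0,Z_+$ independently and uniformly in small fixed balls of these spaces. Put
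$$h_n=\exp\big(\operatorname{Ad}(a_0^n)Z_-+Z_0+\operatorname{Ad}(a_0^{-n})Z_+\big).$$
The law of $h_n$ is absolutely continuous, so almost-everywhere statements apply to it.

**Lemma 8.1.** *Fix a sign $\pm$, an element $w\in G$ normalizing $A$, and $v\in N_{a_0^{\pm1}}$. Put $b=wa_0^{\pm1}w^{-1}$ and $g_n=wvh_ng_0$. Choose $m$ with law $\nu_{g_n}$. For every weight $\chi$ of $F$ and every $\varepsilon>0$, with probability tending to $1$,*
$$\big\|D\gamma_{\pm n}|_{F^\chi(g_n,m)}\big\|\le e^{n(\chi(b)+\varepsilon)} .$$

*Proof.* The points $g_n$ and
$$g_n'=b^ng_n\gamma_{\pm n}^{-1}=w\,(a_0^{\pm n}va_0^{\mp n})\,(a_0^{\pm n}h_na_0^{\mp n})\,(a_0^{\pm n}g_0\gamma_{\pm n}^{-1})$$
lie in a fixed compact set $\Omega$. Let $\chi=\chi_i$. By Proposition 7.1 and Markov's inequality, the desired bound holds on the quotient $F_i/F_{i-1}$. To pass to $F^\chi$, it suffices to bound from below, in probability, the angle between $F^\chi$ and $F_{i-1}$ at the endpoint $(g_n',\gamma_{\pm n}m)$. Given $g_n'$, the splitting there has law $\Lambda(g_n')$.

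For a coset in $N_b\backslash G$, let $\omega_\delta$ be the essential supremum of $\Lambda(g)\{\text{angle}\le\delta\}$ over the points $g$ of the coset that lie in $\Omega$. Apply Proposition 6.1 to a generic $a$ near $b$, so that $N_b\subset N_a$. A continuous family of probability measures over a compact set is tight. So by Fubini's theorem, $\omega_\delta\to0$ almost everywhere as $\delta\to0$.

The law of the coset $N_bg_n'$ has density bounded uniformly in $n$. To see this for the sign $+$, note that the factor containing $v$ is absorbed by $N_b$, and that
$$a_0^nh_na_0^{-n}=\exp\big(\operatorname{Ad}(a_0^{2n})Z_-+Z_0+Z_+\big).$$
For each fixed $Z_-$, the map sending $(Z_0,Z_+)$ to the $N_{a_0}$-coset of this element is a diffeomorphism onto its image, with uniform Jacobian bounds. The other sign is symmetric.

By dominated convergence, $\mathbb E\,\omega_\delta(N_bg_n')\to0$ as $\delta\to0$, uniformly in $n$. This is the required bound on the angle. ∎

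**Step 1: no weight of $F$ vanishes on $a_0$.** Otherwise Lemma 8.1, with $w=v=e$ and both signs, contradicts (8.1). In particular $F^0=0$.

Now let $\theta$ be the highest restricted root of a simple factor. The group $U=\exp\mathfrak g^\theta$ is central in $N$.

**Step 2: the bundle $F^{-\theta}$ is $U$-invariant.** For $H\in\mathfrak a$, let $\Theta(H)$ be the measurable section of $\operatorname{End}F$ that acts on $F^\chi$ by $\chi(H)$. The group $P$ acts on measurable sections modulo $\mu$-null sets. Every element of $P$ commuting with $\exp H$ preserves the Oseledets splitting of $\exp H$, and so fixes $\Theta(H)$. Since $\Theta$ is linear, for $u\in U$ we can write
$$u\cdot\Theta(H)-\Theta(H)=\theta(H)\,\delta(u),$$
where the section $\delta(u)$ is independent of $H$.

Let $\beta$ be a positive root not proportional to $\theta$. Choose $H$ with $\beta(H)=0$ and $\theta(H)=1$. Then $\exp\mathfrak g^\beta$ commutes with $u$ and fixes $\Theta(H)$, so it fixes $\delta(u)$. As the rank is at least $2$, $\theta$ is a sum of two such roots. By (5.2), the group generated by these sets $\exp\mathfrak g^\beta$ contains $U$. Hence $U$ fixes $\delta(u)$, and $\delta(uu')=\delta(u)+\delta(u')$.

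For the dense set of $a\in A$ with $e^{\theta(a)}$ rational, it follows that
$$a\cdot\delta(u)=\delta(aua^{-1})=e^{\theta(a)}\delta(u).$$
By recurrence, $\delta(u)$ has weight $\theta$. So $\delta(u)F^{-\theta}\subset F^0=0$. Thus $u\cdot\Theta(H)$ and $\Theta(H)$ agree on $F^{-\theta}$ for all $H$, which gives $u\cdot F^{-\theta}=F^{-\theta}$.

**Step 3: $F^{-\theta}=0$.** Suppose not. Then $\theta(a_0)>0$ by Step 1. Using an $\mathfrak{sl}_2$-triple, choose $u\in U$ and $v\in\exp\mathfrak g^{-\theta}$ such that $w=u^{-1}vu^{-1}$ normalizes $A$ and acts on it as the reflection in $\theta$.

Put $g_n=vh_ng_0$. Then $u^{-1}g_n=wuh_ng_0$. By $P$-invariance and Step 2, the points $g_n$ and $u^{-1}g_n$ almost surely determine the same measure on $M$ and the same subspaces $F^{-\theta}$.

Apply Lemma 8.1 to $vh_ng_0$ with the sign $+$, and to $wuh_ng_0$ with the sign $-$. In the first case $b=a_0$, and in the second $b=wa_0^{-1}w^{-1}$. In both cases $\theta(b)=\theta(a_0)>0$. So with probability tending to $1$, both $D\gamma_n$ and $D\gamma_{-n}$ contract the same nonzero space $F^{-\theta}(g_n,m)$, where $m\in Y$. This contradicts (8.1).

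**Step 4.** By Corollary 5.3, $\mu$ is invariant under $\exp\mathfrak g^{-\theta}$ for the highest root $\theta$ of every simple factor. These groups and $P$ generate $G$. So $\mu$ is $G$-invariant. ∎

## 9. Proof of Theorem A

An Anosov diffeomorphism has no nonzero tangent vector with bounded orbit. By Theorem C(2), every $P$-invariant element of $\mathcal M$ is $G$-invariant. We combine this with a spectral gap argument, as in [Ne].

Let $\mathrm{vol}\in\mathcal M$ be the product of Haar measure on the Dirichlet domain and a normalized Riemannian volume on $M$. Let $J(g,x)$ be its Radon–Nikodym cocycle. The unitary representation $\pi$ of $G$ on $L^2(X,\mathrm{vol})$ is induced from that of $\Gamma$ on $L^2(M)$.

Suppose that $\Gamma$ preserves no absolutely continuous probability measure. Then $\pi$ has no nonzero invariant vector. Let $\sigma$ be a symmetric, bi-$K$-invariant probability measure on $G$ with a continuous, compactly supported density that is positive near $e$. Since $G$ has property (T), $\|\pi(\sigma)\|\le e^{-c}$ for some $c>0$. Jensen's inequality gives
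$$\frac12\iint\log J\,d\sigma^{*n}\,d\mathrm{vol}\le\log\langle\pi(\sigma)^n1,1\rangle\le-cn .$$

Put $\phi(x)=\int\log J(g,x)\,d\sigma(g)$ and $\lambda_n=\frac1n\sum_{j<n}\sigma^{*j}*\mathrm{vol}$. By the cocycle identity, $\int\phi\,d\lambda_n\le-2c$. The function $\phi$ is continuous on fibers, and the fiberwise supremum of $|\phi|$ is integrable. So integration of $\phi$ is a continuous functional on $\mathcal M$. A limit point $\lambda$ of the $\lambda_n$ is therefore $\sigma$-stationary and satisfies $\int\phi\,d\lambda\le-2c$.

By Furstenberg's theorem [Fu], a $\sigma$-stationary point of the compact convex $G$-space $\mathcal M$ is the $K$-average of a $P$-fixed point. Hence $\lambda$ is $G$-invariant. But then $g\mapsto\int\log J(g,x)\,d\lambda$ is a homomorphism $G\to\mathbb R$, so it vanishes. This contradicts $\int\phi\,d\lambda<0$.

So $\Gamma$ preserves an absolutely continuous probability measure on $M$. In particular, the Anosov diffeomorphism $\gamma_0$ preserves it. Some basic set of $\gamma_0$ then has positive volume. It is both an attractor and a repeller, and hence equals $M$ [Bo, Chapter 4]. Thus $\gamma_0$ is transitive. An absolutely continuous invariant probability measure of a transitive $C^\infty$ Anosov diffeomorphism has a positive $C^\infty$ density, by the Livšic–Sinai theorem [Bo, Chapter 4] and the regularity theorem of [LMM]. This proves Theorem A, and with it Corollary B. ∎
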